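# The Hodge spectra of manifolds of bounded geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\ge 3$, $\kappa>0$ and $r_0>0$, let $\mathbb M(n,\kappa,r_0)$ be the class of closed connected oriented Riemannian $n$-manifolds with $|K_g|\le\kappa$ and $\mathrm{Inj}\ge r_0$. We determine, up to multiplicative constants, all the spectra of the Hodge Laplacian that occur in this class with a given volume. Apart from the symmetries due to the Hodge star, the small coexact eigenvalues in each degree $1\le p\le n-2$ obey a single constraint: their product is at least $e^{-C\,\mathrm{Vol}}$. These spectra are independent of one another and of the spectrum on functions, which is that of an arbitrary graph of bounded degree. All of them occur among the finite coverings of one closed manifold, which is hyperbolic if $n=3$. The coexact spectra can also be prescribed on any given closed oriented manifold, and for $n\ge5$ the spectrum on functions can at the same time be that of any weighted tree.

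## 1 Introduction

On a manifold of bounded geometry, the small eigenvalues of the Laplacian on functions are comparable to those of a graph (see [Ma1]). Mantuano [Ma2] extended this to differential forms, with a simplicial complex in place of the graph. Her theorem gives a lower bound $e^{-C\,\mathrm{Vol}(M)}$ for the first positive eigenvalue. She also found an error in a lemma underlying the polynomial bound of Chanillo and Trèves [CT], and suggested that a polynomial version of the lemma should still hold.

Later work concerns mainly the first eigenvalue in dimension three. Rudd [Ru] constructed hyperbolic 3-manifolds of bounded geometry on which it is exponentially small. Abdurrahman, Adve, Giri, Lowe and Zung [AAGLZ] and Zung [Zu] constructed large 3-manifolds on which it stays away from zero. If no bound is imposed on the geometry, a finite part of the spectrum can be prescribed, by work of Colin de Verdière [CdV], Guerini [Gu] and Jammes [Ja].

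This leaves the following question. *Which sequences are the Hodge spectrum of a manifold of bounded geometry and given volume?* We answer it up to multiplicative constants, which is the precision of a discretization. The answer covers all eigenvalues and all degrees at once.

Let $\lambda_{k,p}(M)$ be the $k$-th eigenvalue on coexact $p$-forms. The main result (Theorem 3.2) says that the spectra occurring with volume comparable to $N$ are exactly those of the form
$$\lambda_{k,p}(M)\asymp\mu_{k,p}\,\max(1,k/N)^{2/n},\qquad 0<\mu_{k,p}\le1,$$
where the $\mu_{k,p}$ have the symmetries imposed by the Hodge star, the $\mu_{k,0}$ are the eigenvalues (truncated at 1) of a connected graph of bounded degree with $N$ vertices, and
$$\prod_{k}\mu_{k,p}\ge e^{-CN}\qquad(1\le p\le n-2).$$
The last inequality is necessary by Lück's determinant argument [Lü]. The new point is that there is no other constraint. Moreover, the finite coverings of a single manifold realize every case. In particular, there is one closed hyperbolic 3-manifold whose coverings reproduce, up to constants, the volume and the whole positive spectrum of every oriented 3-manifold of bounded geometry.

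We then fix the topology (Theorem 4.1). On every closed oriented manifold of dimension $n\ge3$, all the above spectra in degrees $1,\dots,n-2$ are realized by metrics of bounded geometry. If $n\ge5$, the spectrum on functions can simultaneously be that of any weighted tree. We do not know whether trees can be replaced by arbitrary graphs in this statement, or whether it holds for $n=4$.

As a first application, we find the optimal lower bound for $\lambda_{k,p}$ on each manifold. In particular, no bound polynomial in the volume holds on any manifold in any degree $1\le p\le n-2$. As a second application, we find the only relation between two eigenvalues on functions and the volume. We do not give explicit inequalities describing the whole spectrum of a graph.

The paper is organized as follows. Section 2 recalls the discretization theorem and the homotopy invariance of small eigenvalues. Section 3 proves the main result by encoding a sequence in the linking matrix of a family of small spheres. Section 4 constructs large spheres without small eigenvalues and deduces Theorem 4.1. Section 5 contains the applications. Two geometric lemmas are proved in the appendix.

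## 2 Settings

Our statements concern families of objects. The words *bounded* and *uniform*, the positive constants $c,C$ and the sign $\asymp$ refer to constants that depend only on the fixed parameters of the statement. They never depend on the volume or on the index of an eigenvalue.

### 2.1 Laplacian acting on differential forms

Let $M\in\mathbb M(n,\kappa,r_0)$ and $0\le p\le n-1$. We denote by $0<\lambda_{1,p}(M)\le\lambda_{2,p}(M)\le\cdots$ the eigenvalues of $d^*d$ on coexact $p$-forms. They determine the positive spectrum of the Hodge Laplacian in every degree. We put $\bar\lambda_{k,p}=\min(1,\lambda_{k,p})$.

The operator $*d$ gives $\lambda_{k,p}=\lambda_{k,n-1-p}$. If $n=2p+1$ with $p$ even, it is skew-adjoint on coexact $p$-forms, so that $\lambda_{2k-1,p}=\lambda_{2k,p}$.

### 2.2 Chain complexes

Let $C$ be a chain complex of finite-dimensional Euclidean spaces. Let $\bar\lambda_{k,p}(C)$ be the minimum of 1 and the $k$-th positive eigenvalue of $\partial\partial^*$ on $C_p$. If there are fewer than $k$ positive eigenvalues, put $\bar\lambda_{k,p}(C)=1$. For a boundary $z$, let $|z|_{\rm fill}$ be the least norm of a chain with boundary $z$. Then
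$$\bar\lambda_{k,p}(C)^{-1/2}=\max\Big(1,\ \sup_{E}\ \min_{z\in E\setminus 0}\frac{|z|_{\rm fill}}{\|z\|}\Big),\tag{2.1}$$
where $E$ ranges over the $k$-dimensional spaces of $p$-boundaries.

We say that $C$ *has a gap* if $\bar\lambda_{1,p}(C)\ge c$ for all $p$. We write $C\simeq C'$ if there is a chain homotopy equivalence whose maps and homotopies have bounded norms. The next lemma is the argument of Gromov and Shubin [GS].

**Lemma 2.1.** *If $C\simeq C'$, then $\bar\lambda_{k,p}(C)\asymp\bar\lambda_{k,p}(C')$.*

**Proof:** Write $1-gf=\partial H+H\partial$, where $f,g,H$ have norms at most $b$. A boundary $z$ satisfies $|z|_{\rm fill}\le b|fz|_{\rm fill}+b\|z\|$. If the ratio in (2.1) is at least $t\ge2b$ on $E$, then $f$ is injective on $E$ and the ratio is at least $t/2b^2$ on $fE$. The statement follows by symmetry. $\square$

A cell complex $X$ has a real chain complex $C(X)$, in which the cells are orthonormal. Our cell complexes have finitely many local combinatorial types, so they can be replaced by simplicial complexes of bounded degree and of the same dimension.

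A homotopy equivalence is *tame* if its maps and homotopies are uniformly Lipschitz. Simplicial approximation, after a bounded number of subdivisions, turns these into matrices with bounded entries and boundedly many non-zero entries in each row and column. Hence tamely equivalent complexes, or pairs, have equivalent chain complexes.

For a connected graph $G$, we write $\lambda_k(G)$ for the $k$-th positive eigenvalue of $\|df\|^2/\|f\|^2$, and $\bar\lambda_k(G)=\bar\lambda_{k,0}(C(G))$. Given weights $w_v$ on the vertices, we define $\bar\lambda_k(G,w)$ in the same way with $\|f\|^2=\sum w_vf(v)^2$.

**Lemma 2.2.** *Let $G$ be connected and of bounded degree. Suppose that its vertices are partitioned into clusters, each of which is a point or spans a connected subgraph with $\lambda_1\ge c$. Let $G'$ be the multigraph obtained by contracting the clusters, and let $w$ be their sizes. Then $\bar\lambda_k(G)\asymp\bar\lambda_k(G',w)$.*

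**Proof:** Functions on $G'$ are the functions on $G$ that are constant on clusters, which gives one inequality. Conversely, suppose $\lambda_k(G)\le c/2$, and let $f$ lie in the span of the constants and the first $k$ eigenfunctions. Let $\bar f$ be its average on clusters. Then $\|f-\bar f\|^2\le\|df\|^2/c\le\|f\|^2/2$. Hence $\|\bar f\|^2\ge\|f\|^2/2$ and $\|d\bar f\|\le C\|df\|$, and the min-max principle concludes. $\square$

### 2.3 Discretization of a manifold

A manifold of bounded geometry, possibly with boundary, has a uniformly bi-Lipschitz smooth triangulation of bounded degree [Bo]. The number of vertices is comparable to the volume. We write $C(M)$ for its chain complex, which is well defined up to $\simeq$.

**Theorem 2.3** ([Ma1], [Ma2]; see also [Do]). *For $M\in\mathbb M(n,\kappa,r_0)$, $0\le p\le n-1$ and $k\ge1$, we have $\bar\lambda_{k,p}(M)\asymp\bar\lambda_{k,p}(C(M))$.*

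This is the comparison given by the discretizing and smoothing operators of [Ma2, §§3.1–3.2], applied to the cover by open stars, whose nerve is the triangulation. That cover has bounded multiplicity and a uniformly Lipschitz partition of unity. Its intersections are uniformly bi-Lipschitz to a ball. These are the only properties that the construction uses.

## 3 Description of the spectra

Let $n\ge3$, and let $A\ge2$ be an integer.

**Definition 3.1.** Let $N\ge1$. A family $\mu_{k,p}\in(0,1]$, with $k\ge1$ and $0\le p\le n-1$, non-decreasing in $k$, is *$(A,N)$-admissible* if:

- (a) $\mu_{k,p}=\mu_{k,n-1-p}$;
- (b) $\mu_{2k-1,p}=\mu_{2k,p}$ when $n=2p+1$ with $p$ even;
- (c) $\prod_k\mu_{k,p}\ge e^{-AN}$ for $1\le p\le n-2$.

A manifold $M$ *realizes* the family if $\mathrm{Vol}(M)\asymp N$ and, for all $k$ and $p$,
$$\lambda_{k,p}(M)\asymp\mu_{k,p}\max(1,k/N)^{2/n}.$$

**Theorem 3.2.** *Consider the $(A,N)$-admissible families such that $\mu_{k,0}=\bar\lambda_k(G)$ for some connected graph $G$ with $N\ge2$ vertices and degrees at most $A$.*

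1. *Every $M\in\mathbb M(n,\kappa,r_0)$ realizes such a family. The number $A$ and the constants depend only on $n,\kappa,r_0$.*
2. *There is a closed oriented Riemannian $n$-manifold $U$, depending only on $n$ and hyperbolic if $n=3$, such that every such family is realized by a connected finite covering of $U$. The constants depend only on $n$ and $A$.*

After a fixed rescaling, all coverings of $U$ belong to $\mathbb M(n,\kappa,r_0)$. So the two assertions are converse to each other.

### 3.1 From manifolds to sequences

**Lemma 3.3.** *Let $M\in\mathbb M(n,\kappa,r_0)$ have volume $V$. Then*
$$\prod_k\bar\lambda_{k,p}(C(M))\ge e^{-CV}\qquad\text{and}\qquad\lambda_{k,p}(M)\asymp\bar\lambda_{k,p}(M)\max(1,k/V)^{2/n}.$$

**Proof:** The matrix $\partial\partial^*$ has integer entries, so the product of its positive eigenvalues is a positive integer. There are at most $CV$ of them, and each is at most $C$. This gives the first inequality.

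If $k\le V$, then $M$ contains $k$ disjoint balls of a fixed radius, uniformly bi-Lipschitz to a Euclidean ball. Transplant to each of them a fixed compactly supported $p$-form that is not closed, and call these forms $\eta_i$. By restriction to the balls, every primitive of $\sum a_i\,d\eta_i$ has norm at least $c|a|$. Hence $\lambda_{k,p}(M)\le C$, which is the claim in this range.

If $k>V$, multiply all lengths by $(k/V)^{1/n}$. The new manifold is in the same class and has volume $k$. Its $k$-th eigenvalue is at most $C$ by the preceding paragraph. It is at least $c$ by the first inequality and Theorem 2.3. $\square$

By Lemma 3.3 and Theorem 2.3, a manifold of bounded geometry realizes an admissible family as soon as
$$\mathrm{Vol}(M)\asymp N\quad\text{and}\quad\bar\lambda_{k,p}(C(M))\asymp\mu_{k,p}\ \text{ for }0\le p\le\tfrac{n-1}2.\tag{3.1}$$

### 3.2 From sequences to matrices

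Given a partition of $\{1,\dots,N'\}$ into intervals, define an operator $D$ on $\mathbb R^{N'}$ by
$$De_i=\begin{cases}e_i&\text{if $i$ is the last point of its interval,}\\ e_i-2e_{i+1}&\text{otherwise.}\end{cases}\tag{3.2}$$
Matrices of this kind are a known source of exponentially small eigenvalues (see [Gr]). For $1\le p\le(n-1)/2$, put
$$\Lambda_p(D)=D\ \text{ if }2p+1<n,\qquad\Lambda_p(D)=\begin{pmatrix}\theta\,\mathrm{Id}&\pm D^{T}\\D&0\end{pmatrix}\ \text{ if }2p+1=n,$$
where $\theta=0$ for even $p$ and $\theta=\pm2$ for odd $p$. The signs do not affect the singular values.

**Lemma 3.4.** *Let $\mu$ be $(A,N)$-admissible and let $N'\ge3AN$. For each $1\le p\le(n-1)/2$, the partition can be chosen so that the squares of the singular values of $\Lambda_p(D)$, in increasing order, truncated at 1 and continued by 1's, are comparable to $(\mu_{k,p})_k$.*

**Proof:** An interval with $\ell$ points gives a block $1-2J$, where $J$ is the nilpotent shift. Its inverse $\sum_{j<\ell}2^jJ^j$ has norm between $2^{\ell-1}$ and $2^\ell$. On the hyperplane where $J$ is isometric, we have $\|(1-2J)x\|\ge\|x\|$. So the block has one singular value comparable to $2^{-\ell}$, and all the others lie in $[1,3]$.

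If $2p+1=n$, the singular value decomposition of $D$ splits $\Lambda_p(D)$ into $2\times2$ blocks. A singular value $\sigma$ of $D$ gives the two values $\sigma,\sigma$ when $\theta=0$, and the two values $\sqrt{1+\sigma^2}\pm1$ when $\theta=\pm2$. Apart from values comparable to 1, an interval therefore contributes the following squared singular values:

- one of order $4^{-\ell}$, if $2p+1<n$;
- two of order $4^{-\ell}$, if $2p+1=n$ and $p$ is even;
- one of order $16^{-\ell}$, if $2p+1=n$ and $p$ is odd.

For each $k$ with $\mu_{k,p}\le1/2$, take an interval of length $\lceil\log_4(1/\mu_{k,p})\rceil$. In the second case use only even $k$, and in the third case use $\log_{16}$. By (c), the total length is at most $AN/\log2+AN/\log4\le3AN$. Complete the partition by single points. $\square$

### 3.3 From matrices to manifolds

Realizing a matrix by linking numbers is a classical device of surgery [Wa]. Freedman and Hastings [FH] use handle attachments to realize sparse chain complexes by manifolds of bounded geometry. We need the effect of such a construction on each eigenvalue.

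A *local link* in an oriented manifold $M$ of bounded geometry is a family of oriented framed spheres $S_i$, of dimensions between 1 and $n-2$, with disjoint tubular neighbourhoods. We require the neighbourhood of $S_i$ to lie in a smooth ball $B_i$. We also require the balls, with the parts of the link that they contain, to fall into finitely many isometry types. In particular they have bounded overlap.

Let $I_p$ index the $p$-spheres. For $j\in I_p$ and $i\in I_{n-1-p}$, let $(\Lambda_p)_{ij}$ be the intersection number of $S_i$ with a chain in $B_j$ bounded by $S_j$. If $i=j$, one copy is first pushed off along the framing.

**Lemma 3.5.** *Surgery on a local link gives a manifold $M'$ of bounded geometry with $\mathrm{Vol}(M')\asymp\mathrm{Vol}(M)$ and*
$$C(M')\simeq C(M)\oplus\bigoplus_{p=1}^{n-2}\Big[\mathbb R^{I_p}\xrightarrow{\ \Lambda_p\ }\mathbb R^{I_{n-1-p}}\Big],$$
*where the $p$-th bracket lies in degrees $p+1$ and $p$.*

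**Proof:** Let $W$ be the trace of the surgeries, a cobordism from $M$ to $M'$. Using one metric model for each local type, we give $W$ and $M'$ bounded geometry. The exact sequence
$$0\to C(M')\to C(W)\to C(W,M')\to0$$
splits orthogonally in each degree. So $C(M')$ is equivalent to the cone of $C(W)\to C(W,M')$, shifted down by one degree. We compute this map.

The manifold $W$ is tamely equivalent to the union of $M$ and the cores of the handles. Close up the $j$-th core by a bounded chain in $B_j$ to obtain a cycle $z_j$. Then $C(W)\simeq C(M)\oplus E$, where $E$ has orthonormal basis $(z_j)$ and zero differential.

The pair $(W,M')$ is tamely equivalent to the union of $M'$ and the cocores, relative to $M'$. So $C(W,M')\simeq E'$, where $E'$ has the cocores as an orthonormal basis and zero differential. Let $\omega_i$ be a bounded Thom form of the $i$-th core, supported near that core and vanishing near $M'$. Its integral on the $j$-th cocore is $\delta_{ij}$. Hence integration of the $\omega_i$ defines a bounded chain map $\phi$ that represents the equivalence $C(W,M')\simeq E'$.

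On $E$, the matrix of $\phi$ in degree $p+1$ is $\pm\Lambda_p$, by the definition of the linking numbers.

On $M$, the form $\omega_i$ is closed, compactly supported in the ball $B_i$, and of degree less than $n$. So it has a bounded primitive supported in $B_i$. Integrating these primitives, we get $\phi=\beta\partial$ on $C(M)$, where $\beta$ is bounded because the balls have bounded overlap. This null-homotopy gives a bounded triangular isomorphism from the shifted cone of $\phi$ to the stated direct sum. $\square$

We shall use the following links. Let $p\le q=n-1-p$, and let $S'$ be a small standard $q$-sphere, framed by the standard disc that it bounds. A *meridian disc* of $S'$ is a small $(p+1)$-disc meeting $S'$ transversally in one point.

Several disjoint meridian discs can be joined by thin bands along arbitrary arcs to form one embedded disc $P$. Since $P$ has positive codimension, half twists in the bands let us prescribe the signs of the intersections. We frame the $p$-sphere $S=\partial P$ by $P$, except when $n=2p+1$ with $p$ odd. In that case we twist this framing by the clutching map of $TS^{p+1}$, which makes the self-linking number $\pm2$. A neighbourhood of $P$ is a ball containing $S$.

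### 3.4 Proof of the main result

**First assertion.** Let $G$ be the 1-skeleton of a triangulation of $M$. Put $\mu_{k,p}=\bar\lambda_{k,p}(C(M))$ for $p\le(n-1)/2$, and extend by (a). In the situation of (b), replace $\mu_{2k-1,p}$ by $\mu_{2k,p}$. This increases the product, and it changes each term by a bounded factor because $\lambda_{2k-1,p}(M)=\lambda_{2k,p}(M)$. The assertion follows from Lemma 3.3 and (3.1).

We prove the second assertion in four steps.

**First step: the base manifold.** Let $M_0$ be a connected sum of copies of $S^1\times S^{n-1}$ whose fundamental group is free on generators $a,t,u$ and $b_p$, for $1\le p\le(n-1)/2$.

For each such $p$, take a small sphere $S'_p$ of dimension $n-1-p$. Form a disc $P_p$ from three of its meridian discs, with signs $+,-,+$. Join the first to the second along the loop $a$, and to the third along the loop $b_p$. We keep these objects disjoint for different $p$. Let $U_0$ be the result of surgery on all the $S'_p$ and $S_p=\partial P_p$.

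A finite $\pi_1(M_0)$-set $\Omega$ defines a covering $M_\Omega$ of $M_0$. The link lifts to a local link, and surgery on it gives a covering $U_\Omega$ of $U_0$. The lift of $P_p$ at $x\in\Omega$ meets the lifts of $S'_p$ at $x$, $ax$ and $b_px$. Distinct lifts of one sphere lie in disjoint balls, so they do not link. Hence the linking matrix in degree $p$ is $\Lambda_p(1-a+b_p)$, where $1-a+b_p$ acts on $\mathbb R^\Omega$.

The $(n-1)$-skeleton of $M_0$ is a wedge of circles and $(n-1)$-spheres. So $M_\Omega$ has the Schreier graph of $\Omega$ as its 1-skeleton, and $\partial_{p+1}=0$ for $1\le p\le n-2$. By Lemmas 3.5 and 2.1, the numbers $\bar\lambda_{k,0}(C(U_\Omega))$ are comparable to those of the Schreier graph. For $1\le p\le(n-1)/2$, the numbers $\bar\lambda_{k,p}(C(U_\Omega))$ are comparable to the truncated squares of the non-zero singular values of $\Lambda_p(1-a+b_p)$.

**Second step: the covering.** Replace each edge of $G$ by $6A$ parallel edges, and choose an Euler circuit $(v_i)_{i\in\mathbb Z/N'}$. Then $3AN\le N'\le3A^2N$, and each vertex is visited a bounded number of times. Let $\tau$ be a permutation of $\mathbb Z/N'$ whose cycles are the sets $\{i:v_i=v\}$.

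For each $p$, take the partition given by Lemma 3.4. Put $\epsilon_p(i)=1$ if $i$ is the last point of its interval, and $\epsilon_p(i)=-1$ otherwise. Let the generators act on $\Omega=\mathbb Z/N'\times\{\pm1\}$ by
$$a(i,s)=(i+1,s),\quad t(i,s)=(\tau i,s),\quad u(i,s)=(i,-s),\quad b_p(i,s)=(i+1,\epsilon_p(i)s).$$
The action is transitive, and $\mathrm{Vol}(U_\Omega)\asymp N$.

**Third step: the spectrum.** The orbits of $\langle t,u\rangle$ are connected clusters of bounded size. Contracting them gives $G$, with bounded multiplicities on its edges. Lemma 2.2 gives (3.1) for $p=0$.

Split $\mathbb R^\Omega$ into the functions that are even and odd in $s$. On even functions $a=b_p$, so $1-a+b_p$ is the identity. On the odd functions $e_i=\delta_{(i,1)}-\delta_{(i,-1)}$ we have
$$(1-a+b_p)e_i=e_i-(1-\epsilon_p(i))\,e_{i+1}.$$
This is the operator (3.2). So Lemma 3.4 gives (3.1) for $p\ge1$. For $n\ge4$, we take $U=U_0$.

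**Fourth step: dimension three.** Auckly, Kim, Melvin and Ruberman [AKMR] prove that every closed oriented 3-manifold $U_0$ is invertibly $\mathbb Z[\pi_1U_0]$-homology cobordant to a closed hyperbolic manifold $U$. The chain complexes of $U$ and $U_0$ with coefficients in $\mathbb Z[\pi_1U_0]$ are finite and free, so they are homotopy equivalent.

This equivalence consists of finitely many matrices over the group ring. Their norms are bounded uniformly over all permutation representations. Therefore each connected finite covering of $U_0$ corresponds to a connected covering of $U$ with the same degree and an equivalent chain complex. Lemma 2.1 concludes the proof. $\square$

## 4 Prescribing the topology

A *weighted tree* is a finite tree $T$ with weights $w_v\ge\max(1,\deg v)$.

**Theorem 4.1.** *Let $M$ be a closed connected oriented smooth manifold of dimension $n\ge3$. Let $(T,w)$ be a weighted tree of total weight $N$, and let $\mu$ be an $(A,N)$-admissible family with $\mu_{k,0}=\bar\lambda_k(T,w)$.*

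1. *If $n\ge5$, or if all weights are at most $A$, then $\mu$ is realized by a metric $g$ with $(M,g)\in\mathbb M(n,\kappa,r_0)$.*
2. *If $n=3$ or $4$ and the weights are arbitrary, the same holds on the connected sum of $M$ with a rational homology sphere.*

*The constants depend only on $M,A,\kappa,r_0$.*

A vertex of large weight will be represented by a large sphere without small eigenvalues.

**Proposition 4.2.** *For $n\ge3$ there are oriented rational homology spheres $\Sigma_m$ of dimension $n$ and bounded geometry, with $\mathrm{Vol}(\Sigma_m)\asymp256^m$, such that $C(\Sigma_m)$ has a gap. If $n\ge5$, they are diffeomorphic to $S^n$.*

Three-dimensional examples of this kind are due to Zung [Zu]. We first construct real acyclic complexes, and then contractible ones. The idea of attaching cells along integer multiples of approximations to real operators appears in [HRS].

### 4.1 Acyclic 2-complexes

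Let $X$ be a finite presentation complex of $\Gamma=SL_3(\mathbb Z)$. Let $X_k$ be its covering with group $SL_3(\mathbb Z/2^k)$, and let $G_k$ be the 1-skeleton of $X_k$. The graph $G_k$ has $\nu_k$ vertices, where $\nu_0=1$ and $\nu_k=168\cdot256^{k-1}$ for $k\ge1$. The projection $\pi:G_k\to G_{k-1}$ has norm at most 16 on chains.

The group $\Gamma$ has property (T), so the $G_k$ have a gap [BHV]. We also need the following known consequence of (T), for which see [BN]: the operator $\Delta=\partial_2\partial_2^*$ of $X_k$ is at least $c$ on 1-cycles. Indeed, otherwise the Laplacian of $X$ in degree one would not be invertible over the full $C^*$-algebra of $\Gamma$. It would then have a kernel in some unitary representation, whereas (T) implies that the first cohomology of every such representation vanishes.

Choose an integer $b$ that bounds $\|\Delta\|$ for all $k$. Then choose $r$ so large that
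$$h=(1-\Delta/b)^r$$
has norm at most $1/32$ on 1-cycles, and put $L=b^r$. The operator $L(1-h)$ is an integer polynomial in $\Delta$ without constant term. So it sends the edge labelled by a generator $s$ in the Cayley graph to a finite integral cycle. Let $w_s$ be a word, trivial in $\Gamma$, whose loop represents this cycle.

Take the disjoint union of $G_0,\dots,G_m$. For $k\ge1$, join each vertex $v$ of $G_k$ to $\pi v$ by an edge $[v]$. For each edge $e$ of $G_k$, from $u$ to $v$ and labelled $s$, consider the loop
$$\gamma_e=[u]^{-1}\,e\,[v]\,(\pi e)^{-1}.$$
Attach a 2-cell $\sigma_e$ along $\gamma_e^{\,L}\,w_s$, where $w_s$ is read in $G_{k-1}$ starting from $\pi u$. Finally collapse $G_0$ to a point, and call the result $Y_m$. These complexes have finitely many local types.

**Lemma 4.3.** *The complex $Y_m$ has the real homology of a point and has a gap.*

**Proof:** Put $g=h\pi$ on $C_1(G_k)$ for $k\ge2$, and $g=0$ on $C_1(G_1)$. Then $\|g\|\le16$, and $g$ has norm at most $1/2$ on cycles. By construction, for $x\in\bigoplus_{k\ge1}C_1(G_k)$,
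$$\partial\sigma_x=L\big(x-gx+[\partial x]\big),\qquad\|\partial\sigma_x\|^2=L^2\big(\|x-gx\|^2+\|\partial x\|^2\big).$$
Write $x=z+y$, where $z$ is a cycle and $y$ is orthogonal to the cycles. The gap of the $G_k$ gives $\|y\|\le C\|\partial x\|$. Moreover,
$$\tfrac12\|z\|\le\|z-gz\|\le\|x-gx\|+17\|y\|.$$
Hence $\|x\|\le C\|\partial\sigma_x\|$. This gives the gap in degree one and $H_2=0$. Since $Y_m$ is connected and has Euler characteristic 1, we also have $H_1=0$.

In degree zero, apply Lemma 2.2 with the $G_k$ as clusters. We obtain a path with weights $\nu_k$ and with $\nu_k$ edges between $k$ and $k-1$. Since $\nu_k\ge2\nu_{k-1}$, every sequence $(a_k)$ satisfies
$$\sqrt{\nu_k}\,|a_k-a_m|\le\sum_{j>k}2^{-(j-k)/2}\sqrt{\nu_j}\,|a_j-a_{j-1}|.$$
Young's inequality gives $\sum\nu_k(a_k-a_m)^2\le C\sum\nu_k(a_k-a_{k-1})^2$, which is the required gap. $\square$

### 4.2 Contractible 3-complexes

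The complexes $Y_m$ may have a large torsion, which we now remove. Define $f:Y_k\to Y_{k-1}$ by collapsing the subcomplex $Y_1$ to the base point. On the other cells, put
$$v\mapsto\pi v,\qquad e\mapsto\pi e,\qquad[v]\mapsto[\pi v],\qquad\sigma_e\mapsto\sigma_{\pi e}.$$
This is compatible with the attaching maps, and each cell has boundedly many cells in its preimage. Let $Z_m$ be the mapping telescope of $Y_m\to Y_{m-1}\to\dots\to Y_0$. It has dimension 3 and a number of cells comparable to $256^m$. It is contractible, since $Y_0$ is a point.

**Lemma 4.4.** *The complex $Z_m$ has a gap.*

**Proof:** In degree zero, the end of the preceding proof applies with the $Y_k$ as clusters.

For $p\ge1$, a $p$-chain is a pair $(x,y)$ with $x\in\bigoplus_{k\ge0}C_p(Y_k)$ and $y\in\bigoplus_{k\ge1}C_{p-1}(Y_k)$, and
$$\partial(x,y)=(\partial x+y-fy,\ -\partial y).$$
Let $(x,y)$ be a cycle. Then each component $y_k$ is a cycle. If $p=1$, descending induction on $k$ shows also that the coefficients of $y_k$ sum to zero. By Lemma 4.3, $y=\partial y'$ with $\|y'\|\le C\|y\|$. Now
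$$(x,y)+\partial(0,y')=(x+y'-fy',0)$$
is a sum of cycles of the $Y_k$. Lemma 4.3 fills it with a controlled norm. $\square$

### 4.3 Spheres without small eigenvalues

**Proof of Proposition 4.2:** Let $Z$ be a simplicial model of $Z_m$ if $n\ge5$, and of $Y_m$ if $n=3$ or $4$. In both cases $2\dim Z\le n+1$. Let $Q$ be the $(n+1)$-dimensional thickening given by Lemma A.1, and put $\Sigma_m=\partial Q$.

The complex $C(Q)$ has a gap and has the homology of a point. Poincaré–Lefschetz duality, realized by dual cells, is local. So $C_*(Q,\partial Q)$ is equivalent to the cochain complex $C^{n+1-*}(Q)$. Hence it has a gap and is exact in degrees at most $n$.

Let $z$ be a reduced $j$-cycle of $\partial Q$, with $j\le n-1$. Write $z=\partial x$ in $Q$, with $\|x\|\le C\|z\|$. Then $x$ is a relative cycle of degree at most $n$. So $x=\partial y+x'$, where $x'$ lies in $\partial Q$ and $\|y\|\le C\|x\|$. Thus $z=\partial x'$ and $\|x'\|\le C\|z\|$. This shows that $\partial Q$ is a rational homology sphere with a gap.

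If $n\ge5$, then $Q$ is contractible. Its boundary is simply connected, because $Z$ has codimension at least 3. Since $\dim Q\ge6$, the h-cobordism theorem shows that $Q$ is diffeomorphic to a disc [Mi, §9]. $\square$

### 4.4 Proof of Theorem 4.1

**First step: the spectrum on functions.** For each vertex $v$, choose a manifold $\Sigma_v$ from Proposition 4.2 with volume comparable to $w_v$. If the weights are at most $A$, take round spheres instead. Since $w_v\ge\deg v$, we can form the connected sum of the $\Sigma_v$ along $T$ with necks of a fixed size. Add $M$, with a fixed metric, as one more summand, and call the result $M_1$. It has bounded geometry, volume comparable to $N$, and the required diffeomorphism type.

Attaching an $n$-cell to the middle sphere of each neck does not change $\partial_{p+1}$ for $p\le n-2$. The resulting complex is tamely equivalent to the disjoint union of the summands, joined by edges. For $p\ge1$, the map $\partial_{p+1}$ of this last complex is the direct sum of those of the summands. Hence $\bar\lambda_{1,p}(C(M_1))\ge c$ for $1\le p\le n-2$.

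In degree zero we apply Lemma 2.2 with the $\Sigma_v$ as clusters, including the fixed piece $M$ in the adjacent cluster. This gives $\bar\lambda_{k,0}(C(M_1))\asymp\bar\lambda_k(T,w)$.

**Second step: the spectrum on forms.** Let $N'=\lceil3AN\rceil$. By Lemma A.2, after a bounded change of the metric, $M_1$ contains a flat tube of fixed radius divided into $nN'$ congruent cells. Give each $p$ with $1\le p\le(n-1)/2$ its own row of $N'$ cells, partitioned as in Lemma 3.4.

In the $i$-th cell of this row, place a small $(n-1-p)$-sphere $S'_i$. Form $P_i$ from one positive meridian disc of $S'_i$ and two negative meridian discs of $S'_{i+1}$. Omit the last two if $i$ is the last point of its interval. We choose the $P_i$ disjoint, according to a periodic pattern, with bands that avoid the standard discs bounded by the spheres $S'_j$.

The spheres $S'_i$ and $S_i=\partial P_i$, framed as in Section 3.3, form a local link with linking matrices $\Lambda_p(D)$. By Lemmas 3.5 and 3.4, the manifold $M_2$ obtained by surgery satisfies (3.1). A fixed rescaling puts it in $\mathbb M(n,\kappa,r_0)$.

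**Third step: the diffeomorphism type.** Let $i$ be the first point of an interval. The interior of the standard disc bounded by $S'_i$ meets the link in a single point, which belongs to $S_i$. So $S'_i$ is a meridian of $S_i$ with its standard framing. After surgery on $S_i$, it is isotopic to the framed belt sphere, and surgery on it undoes the first surgery. This takes place away from the rest of the link.

We may therefore delete the pair $(S_i,S'_i)$ and repeat the argument with $i+1$. By induction, $M_2$ is diffeomorphic to $M_1$. $\square$

## 5 Applications

### 5.1 The optimal lower bound on differential forms

**Theorem 5.1.** *Let $M$ be a closed connected oriented manifold of dimension $n\ge3$, and let $1\le p\le n-2$. For all large $V$ and all $1\le k\le V$,*
$$c\,e^{-CV/k}\le\inf\big\{\lambda_{k,p}(M,g):(M,g)\in\mathbb M(n,\kappa,r_0),\ \mathrm{Vol}(g)\le V\big\}\le C\,e^{-cV/k}.$$
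*If $n\ge5$, this remains true when the infimum is restricted to metrics with $\lambda_{1,j}\ge c$ for all $j\notin\{p,n-1-p\}$.*

**Proof:** The lower bound follows from Lemma 3.3 and Theorem 2.3. For the upper bound, apply Theorem 4.1 with $N$ a small multiple of $V$ and $\mu_{i,p}=e^{-N/2k}$ for $i\le2k$. Take all other terms in degrees $1,\dots,n-2$ equal to 1, except those imposed by (a). For $T$ take a single vertex if $n\ge5$, and a path otherwise. $\square$

So the exponential dependence on the volume in [Ma2] cannot be improved on any manifold.

### 5.2 Two eigenvalues on functions

In degrees $1,\dots,n-2$, a very small eigenvalue says nothing about the next one. The situation is different for functions.

**Theorem 5.2.** *If $M\in\mathbb M(n,\kappa,r_0)$ has volume $V$ and $1\le k\le l\le V$, then*
$$\lambda_{k,0}(M)\ge c\,\frac{k^2}{lV}\sqrt{\lambda_{l,0}(M)}.$$
*Conversely, let $k<l\le N$ and $0<\alpha\le\beta\le1$. Suppose that $\beta\ge(l/N)^2$ and $\alpha\ge k^2\sqrt\beta/(lN)$. Then every closed connected oriented manifold of dimension $n\ge5$ has a metric in $\mathbb M(n,\kappa,r_0)$ with $\mathrm{Vol}\asymp N$, $\lambda_{k,0}\asymp\alpha$ and $\lambda_{l,0}\asymp\beta$.*

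The condition on $\beta$ is the case $k=l$ of the inequality. Up to a factor $\log^2(k+1)$, the inequality follows from the improved Cheeger inequalities of Kwok, Lau, Lee, Oveis Gharan and Trevisan [KLLOT]. We remove this factor by using effective resistances, for which we refer to [LP].

**Proof:** By Theorem 2.3 and Lemma 3.3, applied to a triangulation with more than $V$ vertices, it suffices to prove the inequality for a connected graph with $N>l$ vertices. Let $\phi_j$ be orthonormal eigenfunctions for its positive eigenvalues $\lambda_j$, and put
$$\Psi(v)=\big(\phi_j(v)/\sqrt{\lambda_j}\big)_j,\qquad s=\bar\lambda_l^{-1/2},\qquad r=128s.$$
The effective resistance $R(u,v)=|\Psi(u)-\Psi(v)|^2$ is a distance, and it is at most 1 on edges.

**First step** (as in [LO]). If $f$ has mean zero, sum the increments of $f|f|$ along a path from $v$ to a change of sign. This gives $f(v)^2\le2\|f\|\,\|df\|$. Taking $f=\sum_{\lambda_j\le\lambda}\phi_j(v)\phi_j$, we get $\sum_{\lambda_j\le\lambda}\phi_j(v)^2\le2\sqrt\lambda$. Summing over the intervals $[4^i\lambda_l,4^{i+1}\lambda_l]$ yields
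$$\sum_{j\ge l}\phi_j(v)^2/\lambda_j\le8s.\tag{5.1}$$

**Second step.** Let $S$ be a maximal $r$-separated set for $R$, and let $m=|S|$. Eliminating the other vertices gives a network on $S$ with the same effective resistances and with conductances $c_{uv}\ge0$. Foster's identity $\sum_{u<v}c_{uv}R(u,v)=m-1$ shows that its Laplacian has trace at most $2(m-1)/r$.

The pseudo-inverse of this Laplacian is the Gram matrix of the centred points $\Psi(v)$, $v\in S$. This matrix therefore has at least $(m-1)/2$ eigenvalues that are at least $r/4$. By (5.1), it is also the sum of a matrix of rank less than $l$ and a non-negative matrix of trace at most $8sm$. Hence $(m-1)/2\le l-1+m/4$, and so $m\le4l$.

**Third step.** Join two points of $S$ when their resistance is at most $3r$. This graph is connected, so a closed walk of at most $8l$ steps visits all of $S$. Let $j=\lceil k/2\rceil$, cut the walk into $j$ nearly equal arcs, and keep the first point of each. Every vertex is within resistance $25rl/j$ of one of these points.

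Their images under $\Psi$ span an affine space of dimension less than $j$. Since $\sum_v\Psi(v)=0$ and $\sum_v\Psi(v)\Psi(v)^T=\mathrm{diag}(1/\lambda_i)$, the sum of the squared distances to such a space is at least $\sum_{i\ge j}1/\lambda_i$. Therefore
$$\frac k{2\lambda_k}\le\sum_{i\ge j}\frac1{\lambda_i}\le\frac{25\,Nrl}{j},$$
which proves the inequality.

**Fourth step: the converse.** Put $s=\beta^{-1/2}$ and $\rho=\min(sl/k,\alpha^{-1/2})$. To a central vertex of weight $10N$, attach

- $k$ paths of length $\lceil\rho\rceil$, each with a terminal vertex of weight $1/(\alpha\rho)\ge\rho$;
- $l-k$ paths of length $\lceil s\rceil$, each with a terminal vertex of weight $s$.

Give the other vertices weight 2. By the hypotheses, the paths have total weight at most $10N$. So the variance of a function vanishing at the centre is comparable to its squared norm. It therefore suffices to compute the eigenvalues with a Dirichlet condition at the centre.

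A path of the first kind has first eigenvalue comparable to $\alpha$. By interlacing, its $(j+1)$-th eigenvalue is at least $c(j/\rho)^2$. A path of the second kind has first eigenvalue comparable to $\beta$. Thus $\lambda_k\asymp\alpha$ and $\lambda_l\le C\beta$.

For a small fixed $\varepsilon$, the number of eigenvalues below $\varepsilon\beta$ is at most $k+k\lfloor l/4k\rfloor<l$. Hence $\lambda_l\asymp\beta$, and Theorem 4.1 concludes the proof. $\square$

## A Appendix

### A.1 Thickening a complex

**Lemma A.1.** *Let $Z$ be a simplicial complex of bounded degree with $2\dim Z\le n+1$. There is a compact oriented $(n+1)$-manifold $Q\supset Z$ of bounded geometry, tamely equivalent to $Z$, such that $\mathrm{Vol}(\partial Q)$ is comparable to the number of vertices of $Z$. If $\dim Z\le n-2$, then $\pi_1(\partial Q)\cong\pi_1(Z)$.*

**Proof:** Colour the vertices with a bounded number of colours, so that vertices at distance at most 4 have different colours. Assign to the colours fixed points in general position in $\mathbb R^{n+1}$, and extend linearly. Two intersecting simplices have at most $n+2$ vertices in all, so the map embeds their union.

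For a small fixed $\rho_0$, take the open $\rho_0$-neighbourhoods of the images of the simplices. Glue two of them along their common part whenever the simplices meet in $Z$. This is an equivalence relation, because disjoint faces of a simplex are a definite distance apart. We obtain an oriented flat manifold containing $Z$, with finitely many local isometry types. Let $d$ be the distance to $Z$ in this manifold.

At every point $x$ where $d$ is small and positive, there is a direction in which $d$ increases at a definite rate. To see this, fix constants $K_0\gg K_1\gg\dots\gg K_{\dim Z}\ge2$. Let $\tau$ be a simplex of least dimension with $\mathrm{dist}(x,\tau)\le K_{\dim\tau}\,d(x)$. By minimality, every simplex within $2d(x)$ of $x$ contains $\tau$. By convexity, moving away from the nearest point of $\tau$ increases the distance to each of these simplices at a rate at least $1/K_0$. A partition of unity combines these directions into a vector field.

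Fix $\rho\ll\rho_0$, mollify $d$ at a fixed scale much smaller than $\rho$, and let $Q$ be the sublevel set at height $\rho$. Its boundary is smooth and transverse to the vector field. Since there are finitely many local types, $Q$ has bounded geometry and $\partial Q$ has the stated volume.

A small neighbourhood of $Z$ has a uniformly Lipschitz retraction onto $Z$, constructed locally. The straight-line homotopy to this retraction, pushed back into $Q$ along the vector field, shows that $Z\subset Q$ is a tame equivalence. Finally, the flow retracts $Q\setminus Z$ onto $\partial Q$. The last assertion follows by general position. $\square$

### A.2 Long tubes

**Lemma A.2.** *Let $M$ be connected, of dimension $n\ge3$ and of bounded geometry, with bounded derivatives of the curvature. Fix $B$. For every integer $\ell\le B\,\mathrm{Vol}(M)$ there is an embedding $[0,\ell]\times D^{n-1}\to M$ such that the derivatives of the embedding and of its inverse are bounded in terms of $B$ and the geometry.*

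**Proof:** Take a maximal $\varepsilon$-separated set for a small fixed $\varepsilon$, and join the points at distance at most $3\varepsilon$. An Euler circuit as in Section 3.4 gives a walk of $\ell$ steps that visits each point a bounded number of times. Move its successive points by at most $\varepsilon/10$ to points $x_i$, and join these by geodesic segments.

For fixed $0<\delta'\ll\delta\ll\varepsilon$, we choose $x_{i+1}$ so that:

- it is at distance at least $\delta$ from all earlier segments;
- the new segment makes an angle at least $\delta$ with the preceding one;
- the new segment is at distance at least $\delta'$ from all other earlier segments.

Only boundedly many earlier segments are nearby. Seen from $x_i$, each of them excludes a thin neighbourhood of a curve in the sphere of directions, which has dimension at least 2. So the excluded positions have small measure, and the choice is possible.

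Round off the corners, and take a thin tubular neighbourhood with a parallel normal frame. $\square$
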